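\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{satz}{Theorem}
\newtheorem{folge}[satz]{Corollary}
\newtheorem{lemma}[satz]{Lemma}
\newtheorem{prop}[satz]{Proposition}
\newtheorem{defi}[satz]{Definition}
\newtheorem{ass}{Additional Assumption}
\renewcommand{\theass}{}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\square$\medskip}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Hi}{\mathcal H}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sk}[2]{\langle #1,#2\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Name}[1]{{\sc #1}}

\begin{document}

\title{Statistical Independence from a Stress-Energy Tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Poincar\'e covariant local quantum theories with a stress-energy tensor are shown to have a split property. In $1+1$ dimensions, given a mass gap, it holds for wedges and hence for double cones. In three or more dimensions each double cone algebra lies in a type I factor which is localised in an arbitrarily narrow spacelike cone. Here massless theories are included, subject to a logarithmic infrared condition on the two-point function of the tensor. No conformal symmetry and no phase space condition is assumed.

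It follows that such theories satisfy the compactness criterion of Haag and Swieca. In the massive two-dimensional case every Haag dual subtheory is a tensor factor, which solves the isotony problem for coset models there.
\end{abstract}

\section{Introduction}

In local quantum physics a theory is an assignment of von Neumann algebras $\B(O)$ to regions $O$ of spacetime. Locality makes the algebras of spacelike separated regions commute. It does not make them independent subsystems. For this one needs the {\em split property} \cite{Bu74,DL84}: if the regions keep a positive distance, their algebras act on different factors of a tensor product decomposition of the Hilbert space. Much of the structure theory rests on this property. It is usually derived from nuclearity conditions \cite{BW86,BDF87}, which are quantitative versions of the compactness criterion of \Name{Haag and Swieca} \cite{HS65}. These conditions restrict the number of local degrees of freedom, and they have to be postulated or checked model by model.

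The split property yields local implementers for all symmetries, in particular local substitutes for energy and momentum. This is the quantum Noether theorem \cite{BDL86}. The present article is concerned with the opposite direction: {\em does a stress-energy tensor force the split property?} One expects so, since every degree of freedom carries energy and should contribute to the fluctuations of the energy density. A generalised free field with continuous mass, for instance, violates the compactness criterion \cite{HS65}, and its stress-energy tensor is too singular to be an operator \cite{DR03}.

The question arises naturally from the work of \Name{K\"oster} \cite{Ko04} on chiral subtheories $\A\subset\B$. Assuming a stress-energy tensor for $\A$, he solved the {\em isotony problem}: the local relative commutants $\A(I)'\cap\B(I)$ increase with $I$ and form the maximal coset model. He proposed the implementers given by the split property as a more general tool, and he asked about other spacetimes. On the circle the two hypotheses have since been related. \Name{Morinelli, Tanimoto and Weiner} \cite{MTW18} proved that diffeomorphism covariance implies the split property, and \Name{Henriques and Tener} \cite{HT26} that it implies finite-dimensional energy eigenspaces. The argument of \cite{MTW18} depends on the Virasoro algebra and on the integer spectrum of the conformal Hamiltonian. The same paper gives a counterexample in $1+1$ dimensions. We know of no result of this kind without conformal symmetry.

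We give an affirmative answer for Poincar\'e covariant theories in every spacetime dimension $d\geq2$ (main theorem \ref{th:main}). The tensor enters only through the vectors which it creates from the vacuum, so no self-adjointness and no energy bounds are needed. For $d=2$ we assume a mass gap and obtain the split property for wedges. This is the hypothesis on which \Name{M\"uger} \cite{Mu98} based the structure theory of massive two-dimensional models. It has so far been verified in examples, through modular nuclearity \cite{BL04,Le08}.

For $d\geq3$ our result has two limitations. We need a weak infrared condition, which holds in all massive and all scale invariant theories. And the type I factor which we find around a double cone algebra is localised in a spacelike cone, not in a bounded region. This gives the independence of any two double cones at a positive spacelike distance, and it gives the compactness criterion. It falls short of the split property for a double cone and the complement of a larger one.

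The idea of the proof is to move one region away from the other. In the next section we state our assumptions and compare the vacuum states which belong to different relative positions of two regions. By the Ward identity these states change with a speed bounded by the fluctuations of a local momentum operator, much as in the inequality of Mandelstam and Tamm.

In the third section we show that the whole way to infinity has finite length. For $d\geq3$ this rests on two facts. The local momentum operator can be chosen such that the vector which it creates is divisible by the square of the mass operator. And only small masses matter when the regions are far apart. The second fact is an adaptation of the proof of Goldstone's theorem by \Name{Ezawa and Swieca} \cite{ES67}.

The fourth section contains the main theorem and its consequences for phase space and for coset models. The appendix relates our assumption to the usual notion of a stress-energy tensor and proves a technical lemma on its trace.

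\section{Partial translations}\label{sec:part}

We work on Minkowski space of dimension $d\geq2$, with metric $\eta=\operatorname{diag}(1,-1,\dots,-1)$ and standard basis $e_0,\dots,e_{d-1}$. {\em Double cones} are the Poincar\'e transforms of the sets $O_r=\{|x^0|+|\mathbf x|<r\}$. The interior of the causal complement of a set $S$ is written $S'$. By a {\em cone} we mean a set $C=y+\Gamma$, where $\Gamma$ is a non-empty, open, convex cone of spacelike vectors. Spacelike cones and wedges are examples.

A {\em theory} $\B$ assigns to each double cone $O$ a von Neumann algebra $\B(O)$ on a separable Hilbert space $\Hi$, with the following properties:
\begin{itemize}
\item The assignment is isotonous, and algebras of spacelike separated double cones commute.
\item It is covariant under a strongly continuous unitary representation $U$ of the proper orthochronous Poincar\'e group. The translations $U(x)=e^{iPx}$ have spectrum in the closed forward light cone.
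\item Up to a phase there is exactly one translation invariant unit vector $\Omega$. It is cyclic for every $\B(O)$.
\end{itemize}
We write $\omega=\sk{\Omega}{\cdot\,\Omega}$, $\alpha_x=\operatorname{Ad}U(x)$, $H=P^0$ and $M=(P^2)^{1/2}$. Scalar products are linear on the right. For an open set $S$, $\B_0(S)$ is the $*$-algebra generated by all $\B(O)$ with $O\subset S$, and $\B(S)$ is its weak closure.

Such a theory is irreducible. Hence $\alpha_{sv}(a)$ tends weakly to $\omega(a)$ as $s\to\infty$, if $v$ is spacelike and $a$ is local.

\begin{defi}
A pair $(S_1,S_2)$ of spacelike separated open sets is {\bf split}, if there is a unitary $V:\Hi\to\Hi\otimes\Hi$ with $VabV^*=a\otimes b$ for all $a\in\B(S_1)$, $b\in\B(S_2)$.
\end{defi}
In this case $\N=V^*(B(\Hi)\otimes1)V$ is a type I factor with $\B(S_1)\subset\N\subset\B(S_2)'$.

Let $O$ be a double cone with time axis parallel to $e_0$. A {\em charge function} for $O$ is a product $f(x)=\vartheta(x^0)\chi(\mathbf x)$ of real test functions of compact support such that $\int\vartheta=1$, and such that $\chi=1$ near every $\mathbf x$ for which $(x^0,\mathbf x)$ is causally connected to $\overline O$ for some $x^0\in\supp\vartheta$.

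Of the stress-energy tensor $\Theta$ we use only the vectors $\theta^{\mu\nu}(g)=\Theta^{\mu\nu}(g)\Omega$. For real $g$ and bounded $X$ we define
\[
\omega\big(i[\Theta^{\mu\nu}(g),X]\big):=i\sk{\theta^{\mu\nu}(g)}{X\Omega}-i\sk{X^*\Omega}{\theta^{\mu\nu}(g)}\,.
\]
For hermitian $X$ this is $2\im\sk{X\Omega}{\theta^{\mu\nu}(g)}$. Let $\tau=\eta_{\mu\nu}\theta^{\mu\nu}$ be the trace, and let $e$ be the projection onto the closed span of the vectors $\tau(g)$. It commutes with $U$.

\begin{ass}
There is a symmetric, Poincar\'e covariant, $\Hi$-valued tempered distribution $\theta^{\mu\nu}$ with these properties:
\begin{enumerate}
\item[(a)] Conservation: $\theta^{\mu\nu}(\partial_\mu g)=0$.
\item[(b)] Locality: $\omega(i[\Theta^{\mu\nu}(g),b])=0$, if $b\in\B_0(S)$ and $S$ is spacelike to $\supp g$.
\item[(c)] Ward identity: if $f$ is a charge function for $O$ and $S$ is spacelike to $\supp f$, then for $a\in\B(O)$, $b\in\B_0(S)$ and all vectors $v$
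\[
\frac{d}{ds}\,\omega\big(\alpha_{sv}(a)\,b\big)\Big|_{s=0}=v_\nu\,\omega\big(i[\Theta^{0\nu}(f),ab]\big)\,.
\]
\item[(d)] Infrared condition: for $d=2$ there is $m_0>0$ with $M\geq m_0$ on $\Omega^\perp$. For $d\geq3$ the spectral measure $\sigma_g$ of $M$ in each of the vectors $(1-e)\theta^{\mu\nu}(g)$ satisfies
\[
\int_{0<m<1}(\log m)^2\,d\sigma_g(m)<\infty\,.
\]
\end{enumerate}
\end{ass}

Conditions (a)--(c) hold for a stress-energy tensor in the usual sense (see the appendix). By covariance they hold in every Lorentz frame. For $d\geq3$ the integral in (d) would be finite automatically without the logarithm, and the point $m=0$ does not contribute. The condition is trivial if there is a mass gap. If $\Theta$ scales with dimension $d$, then $d\sigma_g(m)\leq\text{const}\cdot m^{d-3}dm$ near $0$, so it holds as well. The Additional Assumption is in force throughout this section and the next.

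We now fix two open sets $S_1,S_2$ and translate only the first. Let $\fM(S_1,S_2)$ be the completion of the algebraic tensor product $\B_0(S_1)\odot\B_0(S_2)$ in its largest C$^*$-norm. This norm is finite, because the algebra is spanned by unitaries. If $S_1+x$ is spacelike to $S_2$, there is a representation $\pi_x$ on $\Hi$, and there is always a representation $\pi_\infty$ on $\Hi\otimes\Hi$:
\[
\pi_x(a\otimes b)=\alpha_x(a)\,b\,,\qquad\pi_\infty(a\otimes b)=a\otimes b\,.
\]
The cyclic vectors $\Omega$ and $\Omega\otimes\Omega$ define states $\omega_x$ and $\omega_\infty$ on $\fM(S_1,S_2)$. We call $x$ {\em admissible}, if in addition some double cone is spacelike to both $S_1+x$ and $S_2$. We call $\infty$ admissible, if $S_1'$ and $S_2'$ are not empty. In either case the cyclic vector is also separating for the weak closure of the representation.

Isomorphisms between von Neumann algebras with cyclic and separating vectors are spatial. So, if $0$ is admissible, {\em the pair $(S_1,S_2)$ is split as soon as $\pi_0$ and $\pi_\infty$ are quasi-equivalent.}

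The next lemma reduces quasi-equivalence to a norm estimate. Its proof follows the pattern of \cite{Bu74} and uses a theorem of \Name{Borchers} \cite{Bo67}: let $u(t)$ be a continuous unitary group with positive generator, and let $E,F$ be projections with $EF=0$. If $u(t)Eu(t)^*$ commutes with $F$ for small $|t|$, then $Eu(t)F=0$ for all $t$.

\begin{lemma}\label{lem:quasi}
Let $S_j+te_0\subset\tilde S_j$ for $j=1,2$ and all small $|t|$. Let $x,y$, finite or infinite, be admissible for $(\tilde S_1,\tilde S_2)$. If $\|\omega_x-\omega_y\|<2$ on $\fM(\tilde S_1,\tilde S_2)$, then $\pi_x$ and $\pi_y$ are quasi-equivalent on $\fM(S_1,S_2)$.
\end{lemma}

\begin{pf}
Disjoint states have distance $2$. Hence there is a partial isometry $w\neq0$ which intertwines $\pi_x$ and $\pi_y$ on $\tilde\fM=\fM(\tilde S_1,\tilde S_2)$. Put $F=w^*w$ and $\M=\pi_x(\fM(S_1,S_2))''$. It suffices to show that $F\in\M'$ has central support $1$, since the same argument then applies to $ww^*$ and $\pi_y$.

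Let $E\in\M$ be a projection with $EF=0$. For finite $x$ take $u(t)=e^{itH}$ and $\Psi=\Omega$. For $x=\infty$ take $u(t)=e^{itH}\otimes e^{itH}$ and $\Psi=\Omega\otimes\Omega$. For small $|t|$ the projection $u(t)Eu(t)^*$ lies in $\pi_x(\tilde\fM)''$ and commutes with $F$. Thus $\sk{E\Psi}{u(t)F\Psi}=0$ for all $t$.

The multiples of $\Psi$ are the only vectors invariant under $u$. Averaging over $t$ therefore gives $\|E\Psi\|^2\|F\Psi\|^2=0$. We have $F\Psi\neq0$, because $\Psi$ is cyclic for $\pi_x(\tilde\fM)$. So $E\Psi=0$, and $E=0$ because $\Psi$ is separating for $\M$.
\end{pf}

The Ward identity tells us how fast the states $\omega_x$ change. Let $X=\sum_ja_j\otimes b_j$ be hermitian, with $a_j\in\B(O)$ and $b_j\in\B_0(S)$, and put
\[
X_x:=\alpha_{-x}(\pi_x(X))=\sum_ja_j\,\alpha_{-x}(b_j)\,,\qquad\|X_x\|\leq\|X\|\,.
\]
If $f$ is a charge function for $O$ and $S-x$ is spacelike to $\supp f$, then (c) and translation invariance of $\omega$ give
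\begin{equation}\label{eq:speed}
\frac{d}{ds}\,\omega_{x+sv}(X)\Big|_{s=0}=2\im\sk{X_x\Omega}{v_\nu\theta^{0\nu}(f)}\,.
\end{equation}
The norm of a hermitian functional is determined by its values on such elements $X$.

\begin{lemma}\label{lem:lip}
Let $C=y+\Gamma$ be a cone containing the closure of a double cone $O$, and let $v\in\Gamma$. Then $s\mapsto\omega_{sv}$, $s\geq0$, is Lipschitz continuous in the norm of the dual of $\fM(O,C')$.
\end{lemma}

\begin{pf}
Work in the rest frame of $O$. A slightly larger concentric double cone lies in $C$, so there is a charge function $f$ for $O$ with support in $C$. Since $C+sv\subset C$, the set $C'-sv$ is spacelike to $\supp f$ for all $s\geq0$. By (\ref{eq:speed}), $2\|v_\nu\theta^{0\nu}(f)\|$ is a Lipschitz constant.
\end{pf}

This controls every finite displacement. To reach $\omega_\infty$ we need an integrable bound on the speed.

\section{Momentum flux between distant regions}\label{sec:flux}

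We treat $d\geq3$ first. Fix $\rho>0$ and put $R=\rho+3$. Choose $\vartheta$ with support in $(-1,1)$ and integral $1$. Choose $\chi$ equal to $1$ for $|\mathbf x|\leq R$ and to $0$ for $|\mathbf x|\geq2R$. Then $f=\vartheta\chi$ is a charge function for $O_\rho$. Its spatial derivatives are supported in the shell
\[
\Sigma=\{|x^0|\leq1,\ R\leq|\mathbf x|\leq2R\}\,.
\]
We write $\psi\equiv\psi'$, if $\psi-\psi'$ is a finite sum of vectors $\theta^{\mu\nu}(g)$ with real $g$ supported in $\Sigma$. Repeated indices $i,k$ are summed over $1,\dots,d-1$. By covariance $\theta^{\mu\nu}(\Box g)=-M^2\theta^{\mu\nu}(g)$, where $\Box=\partial_0^2-\Delta$.

The following lemma uses the vector field $\kappa^i=2x^1x^i-|\mathbf x|^2\delta^{i1}$ of an infinitesimal special conformal transformation of space. It serves only as a test function and need not be a symmetry.

\begin{lemma}\label{lem:div}
We have $\theta^{01}(\Box f)\equiv0$ and
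\[
\theta^{01}(f)\equiv M^2\zeta\,,\qquad\zeta:=-\frac{1}{2(d-2)}\,(1-e)\,\theta^{0i}(\kappa^if)\,.
\]
\end{lemma}

\begin{pf}
By conservation $\theta^{01}(\Box f)=-\theta^{k1}(\partial_k\partial_0f)-\theta^{01}(\Delta f)\equiv0$.

Put $g^i=\kappa^if$ and note that
\[
\partial_k\kappa^i+\partial_i\kappa^k=4x^1\delta^{ik}\,,\qquad\partial_i\kappa^i=2(d-1)x^1\,,\qquad\Delta\kappa^i=(6-2d)\,\delta^{i1}\,.
\]
We use conservation twice, together with $\theta^{ii}=\theta^{00}-\tau$:
\begin{align*}
\theta^{0i}(\partial_0^2g^i)&=-\theta^{ki}(\partial_k\partial_0g^i)\equiv-2\theta^{ii}(x^1\partial_0f)\\
&=-2\theta^{00}\big(\partial_0(x^1f)\big)+2\tau(x^1\partial_0f)\\
&=2\theta^{k0}\big(\partial_k(x^1f)\big)+2\tau(x^1\partial_0f)\equiv2\theta^{01}(f)+2\tau(x^1\partial_0f)\,.
\end{align*}
Moreover $\theta^{0i}(\Delta g^i)\equiv(6-2d)\,\theta^{01}(f)$ and $\tau(\partial_0\partial_ig^i)\equiv2(d-1)\,\tau(x^1\partial_0f)$. Together these relations give
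\[
2(d-2)\,\theta^{01}(f)\equiv\theta^{0i}(\Box g^i)-\frac{1}{d-1}\,\tau(\partial_0\partial_ig^i)\,.
\]
By lemma \ref{lem:trace} in the appendix, the last term is $-e\,\theta^{0i}(\Box g^i)$. So the right hand side equals $-M^2(1-e)\theta^{0i}(g^i)$.
\end{pf}

The factor $d-2$ is the reason why the argument for massless theories needs $d\geq3$.

Next we show that a commutator which vanishes in a large region still vanishes after the insertion of suitable functions of the mass. This is the classical device behind the Jost--Lehmann--Dyson representation.

\begin{lemma}\label{lem:jld}
Let $\xi\in\Hi$ and $D=O_\ell+(0,\mathbf y)$. Suppose that $\im\sk{\xi}{\theta^{\mu\nu}(g)}=0$ for all real $g$ supported in $D$. Then
\[
\im\sk{\xi}{\cos(zM)\,\theta^{\mu\nu}(g)}=0
\]
for all real $z$ and $g$ such that $|x^0|+(|\mathbf x-\mathbf y|^2+z^2)^{1/2}<\ell$ on $\supp g$.
\end{lemma}

\begin{pf}
Let $\ell'<\ell$, and let $g_0$ be a real test function supported sufficiently close to the origin. The function
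\[
F(x,z)=\im\sk{\xi}{\cos(zM)\,U(x)\,\theta^{\mu\nu}(g_0)}
\]
is smooth, even in $z$, and solves the wave equation $(\Box-\partial_z^2)F=0$ in $d+1$ dimensions. Its Cauchy data on the hyperplane $z=0$ vanish near the closure of $O_{\ell'}+(0,\mathbf y)$. This hyperplane is not characteristic. Let
\[
Y=\{|x^0|+(|\mathbf x-\mathbf y|^2+z^2)^{1/2}<\ell'\}\,.
\]
By Holmgren's theorem $F$ vanishes on $Y_0=Y\cap\{|z|<\delta\}$ for some $\delta>0$.

The sets $Y_0\subset Y$ are open and convex. Every characteristic hyperplane which meets $Y$ meets the time axis of $Y$, and hence $Y_0$. Under exactly these conditions a solution which vanishes on $Y_0$ vanishes on $Y$ \cite[theorem 8.6.8]{Ho90}. Now integrate $F(\cdot,z)$ against $g$, with $\ell'$ close to $\ell$, and let $g_0$ tend to the delta function.
\end{pf}

Put $\varphi(u)=\int\vartheta(z)\cos(uz)\,dz$, which is a Schwartz function, and
\[
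\varepsilon(r):=\big\|M^2\varphi(\sqrt r\,M)\,\zeta\big\|\,.
\]
This quantity depends only on the two-point function of $\Theta$.

\begin{prop}\label{prop:flux}
Let $d\geq3$ and $r\geq4R$. For hermitian $X\in\B_0(O_\rho\cup O_r')$,
\[
\big|\im\sk{X\Omega}{\theta^{01}(f)}\big|\leq\varepsilon(r)\,\|X\Omega\|\,.
\]
The function $\varepsilon$ is integrable over $[4R,\infty)$.
\end{prop}

\begin{pf}
Put $\xi=X\Omega$ and $\ell=(r-\rho)/2$. For $x\in\Sigma$ let $\mathbf y=(\rho+\ell)\,\mathbf x/|\mathbf x|$. The double cone $D=O_\ell+(0,\mathbf y)$ is spacelike to $O_\rho\cup O_r'$, so lemma \ref{lem:jld} applies by (b).

Since $\rho+\ell\geq2R$, we have $|\mathbf x-\mathbf y|\leq\ell-3$. Also $r<4\ell-8$. For $z^2\leq r$ this gives $|\mathbf x-\mathbf y|^2+z^2<(\ell-1)^2$. As $|x^0|\leq1$, the inequality required in lemma \ref{lem:jld} holds in a neighbourhood of $x$. By a partition of unity we conclude:
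\begin{equation}\label{eq:shell}
\im\sk{\xi}{\cos(zM)\,\psi}=0\qquad\text{for }\psi\equiv0\text{ and }|z|\leq\sqrt r\,.
\end{equation}

Consider the even, smooth function $q(z)=\im\sk{\xi}{\cos(zM)\,\theta^{01}(f)}$. Its second derivative is $\im\sk{\xi}{\cos(zM)\,\theta^{01}(\Box f)}$. By lemma \ref{lem:div} and (\ref{eq:shell}) this vanishes for $|z|\leq\sqrt r$. So $q$ is constant on that interval. For the same reasons $q(z)=\im\sk{\xi}{\cos(zM)M^2\zeta}$ there. Hence
\[
q(0)=\int\vartheta(z)\,q(\sqrt r\,z)\,dz=\im\sk{\xi}{\varphi(\sqrt r\,M)M^2\zeta}\,,
\]
which proves the estimate.

For $m>0$ the substitution $u=rm^2$ gives
\[
\int_{4R}^\infty r(\log r)^2\,m^4\varphi(\sqrt r\,m)^2\,dr=\int_{4Rm^2}^\infty u\,(\log u-2\log m)^2\,\varphi(\sqrt u)^2\,du\,.
\]
For $m\leq1$ this is at most a constant times $1+(\log m)^2$. For $m\geq1$ it is bounded, because then $0<\log r\leq\log u$. For $m=0$ the left hand side is zero. We integrate with respect to the spectral measure of $M$ in $\zeta$. By (d),
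\[
\int_{4R}^\infty r(\log r)^2\,\varepsilon(r)^2\,dr<\infty\,.
\]
Since $1/(r(\log r)^2)$ is integrable, the Cauchy--Schwarz inequality shows that $\varepsilon$ is integrable.
\end{pf}

This strengthens the cluster property of the vacuum to convergence in norm.

\begin{satz}\label{th:cluster}
Let $d\geq3$. Let $C=y+\Gamma$ be a cone containing the closure of a double cone $O$, and let $v\in\Gamma$. Then $\|\omega_{sv}-\omega_\infty\|\to0$ on $\fM(O,C')$ as $s\to\infty$.
\end{satz}

\begin{pf}
After rescaling $v$ we may choose a Lorentz frame in which $v=e_1$. Take $\rho$ with $O\subset O_\rho$. Since $\Gamma$ is an open cone containing $v$, there is $\lambda>0$ such that $O_{\lambda s}+sv\subset C$ for all large $s$. Then $C'-sv\subset O_{\lambda s}'$.

Let $X\in\B(O)\odot\B_0(C')$ be hermitian. For large $s$ the operator $X_{sv}$ lies in $\B_0(O_\rho\cup O_{\lambda s}')$, and $\supp f\subset O_{\lambda s}$. So (\ref{eq:speed}) and proposition \ref{prop:flux} give
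\[
\Big|\frac{d}{ds}\,\omega_{sv}(X)\Big|\leq2\,\varepsilon(\lambda s)\,\|X\|\,.
\]
By weak clustering $\omega_{sv}(X)\to\omega_\infty(X)$. Integration yields
\begin{equation}\label{eq:rate}
\|\omega_{sv}-\omega_\infty\|\leq\frac2\lambda\int_{\lambda s}^\infty\varepsilon(r)\,dr\,,
\end{equation}
and the right hand side tends to zero.
\end{pf}

With a mass gap the bound (\ref{eq:rate}) decreases faster than any power of $s$. In a scale invariant theory it is of order $s^{-(d-2)/4}$.

In two dimensions the boundary of a wedge is a single point in space, and so a whole wedge can be moved. The estimate needed is the elementary one for conserved currents in massive theories \cite{KRS66}. Let $W_R=\{x^1>|x^0|\}$ and $W_L=-W_R$.

\begin{prop}\label{prop:two}
Let $d=2$. On $\fM(W_L,W_R)$ the map $s\mapsto\omega_{-se_1}$, $s>0$, is locally Lipschitz continuous in norm, and it converges in norm to $\omega_\infty$ as $s\to\infty$.
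\end{prop}

\begin{pf}
Choose $\vartheta_0$ with support in $(-\frac14,\frac14)$ and integral $1$. Choose a smooth function $\chi_0$ equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac23,\infty)$. Put
\[
f_s(x)=s^{-1}\vartheta_0(x^0/s)\,\chi_0(x^1/s)\,,\qquad f=f_s-f_s(\cdot+\Lambda e_1)\,.
\]
Let $X=\sum_ja_j\otimes b_j\in\B_0(W_L)\odot\B_0(W_R)$ be hermitian. All $a_j$ lie in $\B(O_L-Le_1)$ for some $L>0$. For large $\Lambda$, $f$ is a charge function for this double cone, and its support is spacelike to $W_R+se_1$. So (\ref{eq:speed}) applies at $x=-se_1$.

The number $\sk{\Omega}{\theta^{01}(f)}$ is real, by (b) with $b=1$. Hence only the component $\psi$ of $\theta^{01}(f)$ in $\Omega^\perp$ contributes to (\ref{eq:speed}). Conservation gives
\[
iH\psi=-\theta^{01}(\partial_0f)=\theta^{11}(\partial_1f)=\big(1-U(-\Lambda e_1)\big)\,\theta^{11}(\partial_1f_s)\,.
\]
As $H\geq m_0$ on $\Omega^\perp$, we obtain for every $n\geq0$
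\[
\Big|\frac{d}{ds}\,\omega_{-se_1}(X)\Big|\leq2\|\psi\|\,\|X\|\leq4\,m_0^{-n-1}\,\big\|\theta^{11}(\partial_0^n\partial_1f_s)\big\|\,\|X\|\,.
\]
The factor in front of $\|X\|$ does not depend on $X$ or $\Lambda$, and it is locally bounded for $s>0$. Since $\theta$ is tempered, it is $O(s^{k-n})$ as $s\to\infty$, with $k$ independent of $n$. So it is integrable at infinity for large $n$. The limit is $\omega_\infty$ by weak clustering.
\end{pf}

\section{Split property}\label{sec:split}

We can now prove the main result.

\begin{satz}[main theorem]\label{th:main}
Let $\B$ be a theory which satisfies the Additional Assumption.
\begin{enumerate}
\item If $d\geq3$, the pair $(O,C')$ is split for every double cone $O$ and every cone $C\supset\overline O$. In particular there is a type I factor $\N$ with $\B(O)\subset\N\subset\B(C')'$.
\item If $d=2$, the pair $(W_1,W_2')$ is split for all wedges with $\overline{W_1}\subset W_2$. The pair $(O,\hat O')$ is split for all double cones with $\overline O\subset\hat O$.
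\end{enumerate}
\end{satz}

\begin{pf}
1. Let $C=y+\Gamma$ and $v\in\Gamma$. For small $\delta>0$ the cone $\tilde C=C+\delta v$ still contains $\overline O$. It also contains the closure of some double cone $\tilde O\supset\overline O$. For small $|t|$ we have $\delta v-te_0\in\Gamma$, hence $\tilde C-te_0\subset C$ and $C'+te_0\subset\tilde C'$. So the pairs $(O,C')$ and $(\tilde O,\tilde C')$ are related as in lemma \ref{lem:quasi}. All $sv$ with $0\leq s\leq\infty$ are admissible, because $\tilde C$ contains double cones spacelike to $\tilde O+sv$.

By lemma \ref{lem:lip} and theorem \ref{th:cluster} there is a finite chain $0=s_0<s_1<\dots<s_n=\infty$ such that consecutive states $\omega_{s_jv}$ have distance less than $2$ on $\fM(\tilde O,\tilde C')$. By lemma \ref{lem:quasi} all the representations $\pi_{s_jv}$ are quasi-equivalent on $\fM(O,C')$. In particular $\pi_0$ and $\pi_\infty$ are, and the pair is split.

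2. Apply the same argument to $(S_1,S_2)=(W_L-\delta e_1,W_R+\delta e_1)$ and $(\tilde S_1,\tilde S_2)=(W_L,W_R)$, using proposition \ref{prop:two}. It shows that $\pi_{-se_1}$ and $\pi_\infty$ are quasi-equivalent on $\fM(S_1,S_2)$ for all $s,\delta>0$. So two opposite wedges at distance $s+2\delta$ form a split pair. Up to order, every pair $(W_1,W_2')$ in the statement is a Poincar\'e transform of one of these.

The set $\hat O'$ is the union of a left wedge $W^l$ and a right wedge $W^r$. There is a right wedge containing $O\cup W^r$ at a positive distance from $W^l$. There is also a left wedge containing $O$ at a positive distance from $W^r$. Using the result for wedges twice, we find that $\B(W^l)\vee\B(O)\vee\B(W^r)$ is naturally isomorphic to the tensor product of the three algebras. This is the required isomorphism of $\B(O)\vee\B(\hat O')$ with $\B(O)\otimes\B(\hat O')$.
\end{pf}

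The first consequence is the compactness criterion of \cite{HS65}. That a split property implies compactness is known from \cite{BDL90}. We give a direct argument which fits our geometry.

\begin{folge}\label{cor:comp}
Let $\B$ satisfy the Additional Assumption, in any dimension $d\geq2$.
\begin{enumerate}
\item For every double cone $O$ and every $\beta>0$ the map $a\mapsto e^{-\beta H}a\Omega$ from $\B(O)$ to $\Hi$ is compact.
\item The group $G$ of all unitaries which fix $\Omega$, commute with $U$ and normalise each $\B(O)$ is strongly compact.
\item If $\B(W)'=\B(W')$ for a wedge $W$, then $\B(W)$ is the hyperfinite factor of type $\mathrm{III}_1$.
\end{enumerate}
\end{folge}

\begin{pf}
1. The unit ball of $\B(O)$ is weakly compact and metrisable. So it suffices to show that $e^{-\beta H}a_n\Omega\to0$ for every bounded sequence $a_n\in\B(O)$ which tends to zero weakly.

Take a wedge $W\supset\overline O$. The pair $(O,W')$ is split, and $O+x\subset W'$ for all $x$ in a non-empty open set. For these $x$ the operators $a_n^*\otimes\alpha_x(a_n)$ tend to zero weakly. Hence so do the operators $a_n^*\alpha_x(a_n)$, and
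\[
\sk{a_n\Omega}{U(x)\,a_n\Omega}\longrightarrow0\,.
\]
The left hand side is the Fourier transform of the spectral measure $\mu_n$ of $P$ in $a_n\Omega$. These measures are uniformly bounded and supported in the forward light cone. If $\mu$ is a vague limit point, its Fourier transform vanishes on an open set, by dominated convergence. It is also the boundary value of a function holomorphic in the forward tube. So $\mu=0$. As $e^{-2\beta p^0}$ vanishes at infinity on the light cone and its interior, $\|e^{-\beta H}a_n\Omega\|^2=\int e^{-2\beta p^0}d\mu_n\to0$.

2. By part 1 the vectors $e^{-H}a\Omega$, $a\in\B(O)$, have relatively compact orbits under $G$. They are dense in $\Hi$. So $G$ is relatively compact in the strong$^*$ topology, and it is closed in this topology.

3. The algebra $\B(W)$ is a factor of type $\mathrm{III}_1$ \cite{Dr75,Lo79}. It is generated by an increasing sequence of algebras $\B(O^{(n)})$ of double cones with closures in $W$. By the main theorem each of them lies in a type I subfactor of $\B(W')'=\B(W)$. Hence $\B(W)$ is approximately finite-dimensional, and there is only one such factor of type $\mathrm{III}_1$ \cite{Ha87}.
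\end{pf}

Compactness passes to subtheories. Thus a theory with a stress-energy tensor as above cannot contain a generalised free field with continuous mass, however the two are coupled.

Finally we return to the isotony problem. A {\em subtheory} $\A\subset\B$ is an isotonous, covariant family of subalgebras $\A(O)\subset\B(O)$ whose restriction to the cyclic subspace $\Hi_\A$ of $\Omega$ is a theory. We call a theory {\em dual}, if $\B(S)'=\B(S')$ for all wedges and all double cones $S$. The proof below is \Name{M\"uger}'s argument for the absence of sectors \cite{Mu98}, combined with the use of tensor splitting made by \Name{Carpi and Conti} \cite{CC01}. What is new is that its hypothesis now follows from a stress-energy tensor. We use the theorem of \Name{Ge and Kadison} \cite{GK96}: if $\M$ is a factor, every von Neumann algebra between $\M\otimes1$ and $\M\otimes B(\mathcal K)$ has the form $\M\otimes\C$.

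\begin{satz}\label{th:coset}
Let $d=2$ and let $\A\subset\B$ be a subtheory. Suppose that $\A$ and $\B$ are dual in their vacuum representations, and that one of them satisfies the Additional Assumption. Then $\Hi=\Hi_\A\otimes\mathcal K$, and there is an isotonous family of algebras $\C(O)$ on $\mathcal K$ such that for all double cones
\[
\B(O)=\A(O)\otimes\C(O)\,,\qquad\A(O)'\cap\B(O)=1\otimes\C(O)\,.
\]
\end{satz}

\begin{pf}
We regard $\A$ as acting on $\Hi_\A$ and write $\pi$ for its action on $\Hi$. It has a mass gap and the split property for wedges. If these are known for $\B$, they pass to $\A$ by restriction, because $\Omega$ is separating for the algebras involved. The wedge algebras of $\A$ are factors \cite{Lo79}. Since $\Omega$ is separating for $\B(W)$, $\pi$ extends to a normal representation of each $\A(W)$.

Write a double cone as $O=W_1'\cap W_2$, with left wedges $\overline{W_1}\subset W_2$. By the split property $\Hi_\A=\Hi_1\otimes\Hi_2$, with $\A(W_1)=\M_1\otimes1$ and $\A(W_2')=1\otimes\M_2$. Duality gives
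\[
\A(W_2)=B(\Hi_1)\otimes\M_2'\,,\quad\A(W_1')=\M_1'\otimes B(\Hi_2)\,,\quad\A(O)=\M_1'\otimes\M_2'\,.
\]
In particular $\A(O)$ is a factor.

Restricting $\pi$ from $\A(W_2)$ and from $\A(W_1')$, we get normal representations of $B(\Hi_1)\otimes1$ and $1\otimes B(\Hi_2)$. We claim that they commute. The image of $\M_1\otimes1$ commutes with all of $\pi(\A(W_1'))$ by locality. The algebra $\M_1'\otimes1$ lies in $\A(O)$, where the two extensions of $\pi$ agree, and it commutes with $1\otimes B(\Hi_2)$ inside $\A(W_1')$. As $\M_1$ is a factor, these two algebras generate $B(\Hi_1)\otimes1$, and the claim follows.

We thus obtain a normal representation $\tilde\pi$ of $B(\Hi_\A)$ which agrees with $\pi$ on $\A(W_2)$ and on $\A(W_1')$. These two algebras generate $B(\Hi_\A)$, so $\tilde\pi$ does not change when $O$ is enlarged. Therefore $\Hi=\Hi_\A\otimes\mathcal K$ and $\pi(a)=a\otimes1$.

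For every wedge, locality and duality now give
\[
\A(W)\otimes1\subset\B(W)\subset\A(W)\otimes B(\mathcal K)\,.
\]
So $\B(W)=\A(W)\otimes\C(W)$, and $\C(W)$ increases with $W$. By duality $\B(O)=\B(W_1')\cap\B(W_2)$, and this equals $\A(O)\otimes\C(O)$ with $\C(O)=\C(W_1')\cap\C(W_2)$. The formula for the relative commutant follows because $\A(O)$ is a factor.
\end{pf}

So the local relative commutants commute with all of $\A$ and form the maximal coset model, as they do in the chiral case \cite{Ko04}. Unlike there, a subtheory and its coset model always generate $\B$. Taking $\A=\B$, we also see that the double cone algebras of a dual, massive theory in $1+1$ dimensions with a stress-energy tensor are factors.

\section{Discussion}

The stress-energy tensor has been used in one way only. It turns the derivative of the vacuum state under a partial translation into a scalar product with a fixed vector, equation (\ref{eq:speed}). From there on all estimates concern its two-point function. In particular the bound (\ref{eq:rate}) makes no reference to the field content of the theory, although it controls the correlations of all observables at once.

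Two features of the main theorem cannot be improved. For $d=2$ some infrared condition is necessary: the example in \cite{MTW18} is diffeomorphism covariant and does not have the split property. For $d\geq3$ the double cone cannot be replaced by a wedge, since translation invariance along the edge prevents two opposite wedges from being split \cite{Bu74}.

Two questions remain open for $d\geq3$. The first is whether the logarithm in condition (d) can be removed. Without it our estimate shows that the lengths of the steps from distance $2^j$ to distance $2^{j+1}$ are square summable, whereas the proof needs them to be summable.

The second is whether the type I factor can be localised in a bounded region. Our method moves one region rigidly to infinity, and this is impossible if the other region surrounds it. By \cite{BDF87} it would suffice to improve the compactness in corollary \ref{cor:comp} to nuclearity with suitable bounds. We have not been able to do so.

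\section*{Appendix}

We first explain why conditions (a)--(c) hold for a stress-energy tensor in the usual sense. Let $\Theta^{\mu\nu}$ be a hermitian, symmetric, conserved Wightman field with the same vacuum and the same representation $U$ as $\B$. Then $\theta^{\mu\nu}(g)=\Theta^{\mu\nu}(g)\Omega$ is a covariant tempered distribution which satisfies (a). If the closure of $\Theta^{\mu\nu}(g)$ commutes with $\B(O)$ whenever $O$ is spacelike to $\supp g$, then (b) holds.

That $\Theta$ generates the translations means the following. Let $f$ be a charge function for $O$, and let $Q$ be the closure of $v_\nu\Theta^{0\nu}(f)$. If $a\in\B(O)$ is differentiable in norm along $v$, then $a$ preserves the domain of $Q$, and $i[Q,a]$ is the derivative of $\alpha_{sv}(a)$ at $s=0$. Now $f$ is also a charge function for a slightly larger double cone. So the Leibniz rule gives, for $b$ as in (c) and small $s$,
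\[
\omega\big(\alpha_{sv}(a)\,b\big)-\omega(ab)=\int_0^s\omega\big(i[Q,\alpha_{tv}(a)\,b]\big)\,dt\,.
\]
Both sides are $\sigma$-weakly continuous in $a$. By smoothing along $v$ the identity extends to all $a\in\B(O)$, and (c) follows by differentiation. For the same reason it is enough to verify this identity on weakly dense subalgebras. For free scalar fields one may take linear combinations of Weyl operators, where it is the usual commutation relation.

It remains to prove the lemma on the trace. It is the scalar part of the K\"all\'en--Lehmann representation of a conserved tensor (cf.\ \cite{CFL91}). We include the proof because we do not assume a mass gap.

\begin{lemma}\label{lem:trace}
Let $d\geq3$, and let $\theta^{\mu\nu}$ be symmetric, covariant and conserved. Then
\[
e\,\theta^{\mu\nu}(\Box g)=\frac{1}{d-1}\,\tau\big((\eta^{\mu\nu}\Box-\partial^\mu\partial^\nu)\,g\big)\,.
\]
In particular $e\,\theta^{0i}(\Box g)=\tau(\partial_0\partial_ig)/(d-1)$.
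\end{lemma}

\begin{pf}
The two-point function of $\tau$ is the Fourier transform of a Lorentz invariant positive measure $\sigma$ on the closed forward light cone. We identify $e\Hi$ with $L^2(\sigma)$ such that $\tau(g)$ becomes the Fourier transform $\hat g$. By translation covariance $e\,\theta^{\mu\nu}(g)=t^{\mu\nu}\hat g$, with a locally square integrable, symmetric tensor $t^{\mu\nu}(p)$. Almost everywhere we have $\eta_{\mu\nu}t^{\mu\nu}=1$ and $p_\mu t^{\mu\nu}=0$. After a change on a null set, $t$ is Lorentz covariant.

For $p\neq0$, timelike or lightlike, a symmetric tensor which is invariant under the stabiliser of $p$ has the form $A\,\eta^{\mu\nu}+B\,p^\mu p^\nu$. The two conditions then read $dA+Bp^2=1$ and $A+Bp^2=0$. So $A=1/(d-1)$ and $Bp^2=-1/(d-1)$. In particular the lightlike vectors form a null set, and
\[
p^2\,t^{\mu\nu}(p)=\frac{p^2\eta^{\mu\nu}-p^\mu p^\nu}{d-1}
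\]
almost everywhere. At $p=0$ both sides vanish. This is the claim in momentum space.
\end{pf}

\end{document}
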